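\documentclass[11pt,a4paper]{article}

\usepackage{geometry}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{booktabs}
\usepackage{enumitem}
\usepackage[round]{natbib}
\usepackage[colorlinks=true,linkcolor=red,citecolor=blue]{hyperref}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\dd}{\,\mathrm{d}}

\begin{document}

\title{Noise-adaptive matrix completion by extreme expectile scores, with an application to quantized data}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The error of low-rank matrix completion is usually measured against the standard deviation of the noise or, in sharper results, against its Fisher information. Neither gives the right order of magnitude for uniform, exponential or other sufficiently short-tailed noise, whose Fisher information is infinite. We determine the minimax entrywise error for incoherent matrices of bounded rank, up to a constant factor, for each noise distribution in a class containing all centered log-concave laws and the usual heavy-tailed laws with finite variance. One polynomial-time estimator attains this rate without knowing the noise distribution, with no symmetry assumption and no condition on the singular values. It also returns simultaneous confidence intervals whose length has the same order. For an $n\times n$ matrix with a fraction $\pi$ of entries observed under uniform noise, the error is of order $\log n/(\pi n)$, the square of the classical rate. The method inverts the stop-loss transform of the residuals at increasingly extreme levels, following an idea from extreme expectile estimation. We derive consequences for principal components and for quantized observations.
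\end{abstract}

\section{Introduction}
\label{sec:intro}

Matrix completion is the problem of recovering a low-rank matrix $M\in\mathbb{R}^{n_1\times n_2}$ from observations
\begin{equation}
\label{eq:model}
Y_{ij}=M_{ij}+\varepsilon_{ij},\qquad (i,j)\in\Omega .
\end{equation}
Each entry belongs to $\Omega$ independently with known probability $\pi\in(0,1]$. The errors $\varepsilon_{ij}$ are independent of $\Omega$ and i.i.d., with mean $0$, variance $\sigma^2$ and unknown distribution function $F$. The case $\pi=1$ is matrix denoising. We write throughout
\[
n=\min(n_1,n_2)\geq 2,\qquad N=n_1n_2,\qquad \ell=\log N .
\]
After the noiseless theory of \citet{CR09}, mean squared error bounds were obtained by \citet{KMO10} and \citet{KLT11}, among others. Entrywise bounds came later \citep{AFWZ20,CCFMY20}. For incoherent, well-conditioned matrices of bounded rank they have order $\sigma\sqrt{\ell/(\pi n)}$, and \citet{WF22} considered heavy-tailed errors. It is also known that $\sigma$ is not the right measure of difficulty for non-Gaussian noise. When the noise density is smooth, its Fisher information takes the place of $\sigma^{-2}$ \citep{LKZ15,PWBM18}. \citet{MRY18}, whose work is the closest to ours, obtained the resulting minimax risk of matrix denoising in operator norm and showed that it can be reached without knowing the density.

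This theory leaves the rate undetermined when the Fisher information is infinite, as it is for rounding errors, for one-sided errors such as the exponential, and for many Beta distributions. The corresponding question for a location parameter has recently been answered under shape constraints. After the first rate-adaptive results of \citet{KXZ23}, \citet{CV25} attained the two-point testing rate up to logarithms for mixtures of symmetric log-concave densities, and \citet{WG26} attained it up to a constant for symmetric log-concave densities. \citet{CS26} treat linear regression with symmetric errors. These results do not cover~\eqref{eq:model}. A row of $M$ is a regression on factors that are deterministic and unknown, and any error in those factors blurs the edge of the noise density, which is the source of the fast rate. To our knowledge, neither the minimax rate of~\eqref{eq:model} under such noise nor an efficient method attaining it has been available.

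We provide both. Let $f$ and $Q$ be the density and quantile function of the noise, and set
\begin{equation}
\label{eq:rate}
\I(t)=\int_t^{1-t}\left(\frac{f(Q(u))}{\min(u,1-u)}\right)^2\dd u,\qquad r(t)=\sqrt{\frac{t}{\I(t)}},\qquad 0<t\leq \tfrac14 .
\end{equation}
We prove that the minimax entrywise error is of order $r(\ell/(\pi n))$, unless the prior bound on the entries is smaller. The lower bound holds for estimators that know $F$. The upper bound is attained by one estimator that does not, and its constant is uniform over all centered log-concave distributions. The function $r(t)$ is of order $\sigma\sqrt t$ for Gaussian noise and $\sigma t$ for uniform noise.

The idea comes from the work of \citet{DPS22} on the extreme expectiles of short-tailed distributions. Expectiles are defined by asymmetric least squares \citep{NP87}. Building on \citet{J94}, those authors analyze a sample expectile by inverting a monotone function of the empirical stop-loss transform. For a sample of size $m$ they find a standard error of order $a/\sqrt{mp}$, where $p$ is the probability of exceeding the expectile and $a$ is the scale of the tail at that point. If the extreme value index is below $-1/2$, this standard error \emph{decreases} as the level becomes more extreme. We use the same inversion to turn each residual into an almost unbiased measurement of the current error in its entry. A low-rank fit to these measurements halves the error. The tail of the residuals then becomes sharper, a more extreme level can be used, and the argument repeats.

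Section~\ref{sec:main} relates $r$ to extreme expectiles, constructs the estimator and states the upper and lower bounds. Section~\ref{sec:appli} applies them to standard noise models, principal components and quantization. All proofs are in Appendix~\ref{sec:proofs}.

\section{Main results}
\label{sec:main}

\subsection{Connection between extreme expectiles and the attainable rate}
\label{sec:connect}

We write $\|\cdot\|_\infty$, $\|\cdot\|$ and $\|\cdot\|_{\mathrm F}$ for the entrywise maximum, operator and Frobenius norms, and $|\cdot|$ for the Euclidean norm. For $\nu\geq1$ and $\rho_0>0$, let $\mathcal{M}(\nu,\rho_0)$ be the set of matrices $M$ with $\|M\|_\infty\leq\rho_0$ whose column and row spaces have orthogonal projections $P_1$ and $P_2$ satisfying
\[
\max_i (P_1)_{ii}\leq \nu/n_1,\qquad \max_j (P_2)_{jj}\leq \nu/n_2 .
\]
This is the usual incoherence condition, $\nu$ being the product of the rank and the incoherence parameter. Taking traces shows that the rank is at most $\nu$. We use two conditions on the noise, indexed by $\kappa\geq1$.

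\vskip1ex
\noindent
Condition $\mathcal{B}(\kappa)$ \ The noise has mean $0$, finite variance $\sigma^2$ and a density $f\leq\kappa/\sigma$.

\vskip1ex
\noindent
Condition $\mathcal{C}(\kappa)$ \ Condition $\mathcal{B}(\kappa)$ holds. On the open interval $\{0<F<1\}$ the density is positive and locally absolutely continuous, and $\min(F,1-F)\,|f'|\leq\kappa f^2$ almost everywhere.

\vskip1ex
The last inequality is the condition of \citet{CRe78}. It allows $f$ to jump at the ends of its support. Every centered log-concave law satisfies $\mathcal{C}(1)$. Indeed, $\sigma f\leq 1$ by Lemma~5.5 of \citet{LV07}, and $h=f\circ Q$ is concave and nonnegative, so that $|h'(u)|\leq h(u)/\min(u,1-u)$. Student laws with more than two degrees of freedom, and centered Generalized Pareto laws with index in $[-1,1/2)$, satisfy $\mathcal{C}(\kappa)$ for some $\kappa$.

Put $u_*=\min(u,1-u)$ and let $a(u)=u_*/h(u)$ be the scale of the tail at level $u$. The dyadic levels are
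\[
p_j=2^{-|j|-1}\ \ (j\in\mathbb{Z}),\qquad u_j=1-p_j\ \ (j\geq0),\qquad u_j=p_j\ \ (j\leq 0),\qquad a_j=a(u_j).
\]
We first explain~\eqref{eq:rate} informally. With $\varphi(x)=\E(\varepsilon-x)_+$ the stop-loss transform, the $\tau$th expectile $\xi$ of the noise solves $(2\tau-1)\varphi(\xi)=(1-\tau)\xi$. If the noise is shifted by a small amount $y$, then
\[
\E(\varepsilon+y-\xi)_+=\varphi(\xi-y)\approx\varphi(\xi)+py,\qquad p=1-F(\xi).
\]
Hence $\{(\varepsilon+y-\xi)_+-\varphi(\xi)\}/p$ measures $y$, with a variance of order $a(1-p)^2/p$. This is the order found in Theorem~1 of \citet{DPS22}. Measurements at different dyadic levels are weakly correlated, so their precisions $p_j/a_j^2$ should add up. A row has about $\pi n$ observed entries, and only the levels $p_j\gtrsim t=\ell/(\pi n)$ are populated in every row. This suggests the error $(t/\sum_{p_j\geq t}p_j/a_j^2)^{1/2}$. Our first result identifies this quantity with $r(t)$ and shows that shifts of this size are hard to detect.

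\begin{proposition}
\label{prop:rate}
Assume $\mathcal{C}(\kappa)$. There is a constant $C$, depending only on $\kappa$, such that the following hold for all integers $k\geq1$ and all $t\in(0,1/4]$.
\begin{enumerate}[label=(\roman*)]
\item $C^{-1}\I(p_k)\leq\sum_{1\leq|j|\leq k}p_j/a_j^2\leq C\,\I(p_k)$.
\item The function $r$ is increasing, $r(t)\leq C\,r(t/2)$, and $\sigma t/(\sqrt2\kappa)\leq r(t)\leq 6\sigma\sqrt t$.
\item If $|\delta|\leq r(t)$, then $\int(\sqrt{f(x-\delta)}-\sqrt{f(x)})^2\dd x\leq(6+\kappa/2)^2\,t$.
\end{enumerate}
\end{proposition}

\begin{remark}[Comparison with the location problem]
A multiscale description of the two-point testing rate is due to \citet{WG26}, in the symmetric location problem. Proposition~\ref{prop:rate} gives the version we need, for noise that may be asymmetric or heavy-tailed.
\end{remark}

\subsection{Asymmetric least squares refinement}
\label{sec:algo}

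The estimator takes as input the upper bounds $\kappa$, $\nu$ and $\rho_0$. Let $c_0\leq 1/100$ be a sufficiently small absolute constant, and set
\[
\eta=\frac{c_0}{\kappa\nu},\qquad \theta_0=\frac{\ell}{\eta^{6}n}.
\]
The data are read in disjoint batches. Give each observed entry an independent label, uniform on $(0,\pi]$. If all labels up to $T$ have been read, starting from $T=0$, a \emph{batch of rate} $\theta$ consists of the entries with label in $(T,T+\theta(1-T)]$. It contains each unread entry independently with probability $\theta$. The sum of all the rates used is not allowed to exceed the budget $\eta^2\pi$.

A step starts from a matrix $\widetilde M$ and a number $\rho$, which is meant to bound $\|M-\widetilde M\|_\infty$. Set $b=\rho/\eta$ and form the perturbed residuals
\[
R_{ij}=Y_{ij}-\widetilde M_{ij}+bZ_{ij},
\]
where the $Z_{ij}$ are simulated independently from the density $e^{-|z|}/2$. The step has four parts, each of which uses one batch.

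\begin{enumerate}[label=(\alph*), wide, labelindent=0pt]
\item \emph{Levels and score.} Draw a batch of rate $\theta_0$. For each $j$ with $p_j\geq 1/n$, let $\widehat q_j$ be its $\lceil\theta_0Np_j\rceil$th largest residual if $j\geq0$, and its $\lceil\theta_0Np_j\rceil$th smallest residual if $j<0$. For $j\geq1$ put $J_j=[\widehat q_{j-1},\widehat q_j]$ and $J_{-j}=[\widehat q_{-j},\widehat q_{1-j}]$, and let $w_j$ be the length of $J_j$. Define
\[
\widehat\I_k=\sum_{1\leq|j|\leq k}\frac{p_j}{w_j^2},\qquad K=\min\{k\geq1:\ p_k\geq 1/n,\ b^2\widehat\I_k\geq p_k\}.
\]
Set $p=p_K$, $\theta=\theta_0/p$ and $\phi=\psi/\widehat\I_K$, where
\begin{equation}
\label{eq:score}
\psi(x)=\sum_{j=1}^K\left\{\frac{(x-\widehat q_{j-1})_+-(x-\widehat q_j)_+}{w_j^2}-\frac{(\widehat q_{1-j}-x)_+-(\widehat q_{-j}-x)_+}{w_{-j}^2}\right\}.
\end{equation}

\item \emph{Centering.} Let $N'$ be the number of unread entries, and draw a batch of rate $\theta$. Let $[\,\cdot\,]_H$ denote truncation to $[-H,H]$, with $H=\eta\rho\theta N/\ell$. Summing over the batch, compute
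\[
\overline\phi=\frac1{\theta N'}\sum\phi(R_{ij}),\qquad \overline R=\frac1{\theta N'}\sum[Y_{ij}-\widetilde M_{ij}]_H .
\]
For the entries read in (c) and (d), put $\zeta_{ij}=\phi(R_{ij})-\overline\phi+\overline R$.

\item \emph{Subspaces.} Draw a batch of rate $\theta$. Let $S$ be the matrix equal to $\zeta_{ij}/\theta$ on the batch and to $0$ elsewhere. Let $UDV^\top$ be the part of the singular value decomposition of $\widetilde M+S$ whose singular values exceed $\lambda=\rho\sqrt N/(16\nu)$.

\item \emph{Update.} Draw another batch of rate $\theta$ and form $S'$ in the same way. Obtain $U_\circ$ from $U$ by setting to zero the rows of norm larger than $\nu/(\eta\sqrt{n_1})$, and $V_\circ$ from $V$ likewise, with $n_2$ in place of $n_1$. Return the number $\rho/2$ and the matrix
\begin{equation}
\label{eq:update}
L_1D^{-1}L_2^\top,\qquad\text{where}\quad L_1=\widetilde MV+S'V_\circ,\quad L_2=\widetilde M^\top U+S'^\top U_\circ .
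\end{equation}
This matrix is $0$ if no singular value exceeds $\lambda$.
\end{enumerate}

We start from $(\widetilde M,\rho)=(0,\rho_0)$ and iterate. The procedure halts when the next batch would exceed the budget, or when part (a) fails, meaning that the $\widehat q_j$ are undefined or not strictly increasing, or that $K$ does not exist. Its output $(\widehat M,\widehat\rho)$ is the pair with which the last, uncompleted step began. There are at most $n$ steps, each involving one singular value decomposition, so the running time is polynomial.

The first theorem says that $\widehat\rho$ is a valid error bound. It needs no shape or smoothness assumption.

\begin{theorem}
\label{theo:valid}
If $\mathcal{B}(\kappa)$ holds and $M\in\mathcal{M}(\nu,\rho_0)$, then $\Prob(\|\widehat M-M\|_\infty\leq\widehat\rho)\geq1-1/N$.
\end{theorem}

\begin{remark}[On the score]
The derivative of the asymmetric squared loss $|\tau-\ind\{x\leq q\}|(x-q)^2/2$ is $(1-\tau)(x-q)+(2\tau-1)(x-q)_+$. Up to a constant and a factor, each fraction in~\eqref{eq:score} is therefore a difference of two expectile scores. Taking differences keeps $\psi$ bounded, which accommodates heavy tails. The slope of $y\mapsto\E\psi(R+y)$ is a weighted sum of probabilities, and these are close to the $p_j$ by construction. The inversion thus requires no density estimate.
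\end{remark}

\begin{remark}[Other borrowed ingredients]
Smoothing by added noise goes back to \citet{S75} in adaptive location estimation; see \citet{GLP23} for finite samples. Contraction on fresh batches is familiar in matrix completion \citep{HW14,JN15}. Formula~\eqref{eq:update} is a generalized Nystr\"om approximation \citep{N20}. What is specific to our procedure is that the score changes with the current accuracy.
\end{remark}

\subsection{Selection of the extreme level and rate of convergence}
\label{sec:rate}

The rule defining $K$ aims at the level $p$ at which $r(p)$ is comparable to the smoothing scale $b$. A step then uses a fraction of the entries proportional to $\ell/(np)$. Under $\mathcal{C}(\kappa)$ these fractions grow geometrically once $b$ falls below $\sigma$. From then on, the last step accounts for a fixed share of the total, and splitting the sample costs only a constant factor.

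\begin{theorem}
\label{theo:upper}
There are constants $c,C>0$, depending only on $\kappa$, with the following property. Assume that $\mathcal{C}(\kappa)$ holds and that $M\in\mathcal{M}(\nu,\rho_0)$. Put $t=\nu^8\ell/(\pi n)$ and suppose that $t\log(2+\nu\rho_0/\sigma)\leq c$. Then, with probability at least $1-1/N$,
\[
\|\widehat M-M\|_\infty\leq\widehat\rho\leq\min\{\rho_0,\ C\,r(t)\}.
\]
\end{theorem}

The bound is non-asymptotic, so $F$ may change with the dimensions. For bounded $\nu$ it is never of larger order than $\sigma\sqrt{\ell/(\pi n)}$, by Proposition~\ref{prop:rate}(ii). No lower bound on the nonzero singular values of $M$, and no bound on their ratio, is assumed.

The next result shows that knowledge of $F$ would not improve the rate.

\begin{theorem}
\label{theo:lower}
Assume $\mathcal{C}(\kappa)$, $\nu\geq4$ and $\ell\leq\pi n/4$. There is $c>0$, depending only on $\kappa$, such that every estimator $\check M$, even one that depends on $F$, satisfies
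\begin{align*}
\sup_{M\in\mathcal{M}(\nu,\rho_0)}\Prob\left(\|\check M-M\|_\infty\geq c\min\left\{\rho_0,\ r\!\left(\frac{\ell}{\pi n}\right)\right\}\right)&\geq1-\exp(-N^{1/4}/4),\\
\sup_{M\in\mathcal{M}(\nu,\rho_0)}\frac1N\,\E\|\check M-M\|_{\mathrm F}^2&\geq c\min\left\{\rho_0,\ r\!\left(\frac{1}{\pi n}\right)\right\}^2 .
\end{align*}
\end{theorem}

By Proposition~\ref{prop:rate}(ii), multiplying the argument of $r$ by a constant changes $r$ by at most a constant factor. The two theorems therefore match.

\begin{corollary}
\label{coro:minimax}
Fix $\kappa\geq1$ and $\nu\geq4$. There is $C=C(\kappa,\nu)$ such that, for every $F$ satisfying $\mathcal{C}(\kappa)$ and whenever $\pi n\geq C\ell\log(2+\rho_0/\sigma)$, the minimax entrywise error over $\mathcal{M}(\nu,\rho_0)$, in probability, is of order
\[
\min\left\{\rho_0,\ r\!\left(\frac{\log(n_1n_2)}{\pi\min(n_1,n_2)}\right)\right\},
\]
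with constants depending only on $\kappa$ and $\nu$. The estimator $\widehat M$ attains it for all such $F$.
\end{corollary}

\begin{remark}[On confidence intervals]
The intervals $[\widehat M_{ij}-\widehat\rho,\widehat M_{ij}+\widehat\rho]$ cover all entries simultaneously with probability at least $1-1/N$, uniformly over the noise laws satisfying $\mathcal{B}(\kappa)$. In the setting of Corollary~\ref{coro:minimax}, their length has the optimal order for the actual noise distribution.
\end{remark}

\begin{remark}[What is not settled]
The rate is sharp for bounded $\nu$. Theorem~\ref{theo:upper} allows $\nu$ to grow, but we do not expect the power $\nu^8$ to be optimal. For the root mean squared error, our bounds differ by the factor $\ell$ in the argument of $r$. We do not obtain exact constants, which \citet{MRY18} do for smooth densities, and we have not tuned the procedure for numerical use.
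\end{remark}

\section{Application to principal components and quantized data}
\label{sec:appli}

In this section $\nu\geq4$ is fixed, $t=\ell/(\pi n)$, and the sampling condition of Corollary~\ref{coro:minimax} is in force.

Consider first a fixed law satisfying $\mathcal{C}(\kappa)$ for which $h(u)\asymp u^{1+\gamma_-}$ as $u\downarrow0$ and $h(u)\asymp(1-u)^{1+\gamma_+}$ as $u\uparrow1$. The numbers $\gamma_\pm$ are the extreme value indices of its two tails. With $\gamma=\min(\gamma_-,\gamma_+)$ we have $\I(t)\asymp\int_t^{1/2}u^{2\gamma}\dd u$, which gives Table~\ref{tab:rates}. The shorter tail determines the rate, and the transition occurs at $\gamma=-1/2$. The Gaussian law also has $r(t)\asymp\sqrt t$.

\begin{table}[ht]
\centering
\begin{tabular}{lll}
\toprule
Index & Examples (centered) & $r(t)$\\
\midrule
$\gamma>-1/2$ & Laplace, Student, Beta$(3,5/2)$ & $\sqrt t$\\
$\gamma=-1/2$ & triangular, Beta$(2,2)$ & $\sqrt{t/\log(1/t)}$\\
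$-1<\gamma<-1/2$ & semicircle ($\gamma=-2/3$) & $t^{-\gamma}$\\
$\gamma=-1$ & uniform, exponential & $t$\\
\bottomrule
\end{tabular}
\caption{Order of the minimax entrywise error, with $t=\ell/(\pi n)$, when $\rho_0\geq r(t)$.}
\label{tab:rates}
\end{table}

We turn to principal components. Let $M$ have rank $d\geq1$ and smallest nonzero singular value $s_d$, and let $\widehat P$ be the projection on the first $d$ left singular vectors of $\widehat M$. Since $\|(I-\widehat P)\widehat M\|\leq\|\widehat M-M\|$, we have $\|(I-\widehat P)M\|\leq2\|\widehat M-M\|\leq2\sqrt N\|\widehat M-M\|_\infty$. Theorem~\ref{theo:upper} then gives, with probability at least $1-1/N$,
\[
\|\widehat P-P_1\|=\|(I-\widehat P)P_1\|\leq C\sqrt N\,r(t)/s_d .
\]
For a fully observed $n\times n$ matrix with uniform or exponential noise, the principal subspace is therefore estimated consistently as soon as $s_d/(\sigma\log n)\to\infty$. By comparison, the detection threshold of ordinary principal component analysis is of order $\sigma\sqrt n$ \citep{BGN12}.

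Finally, suppose that the observed entries are perturbed by independent Gaussian errors $e_{ij}$ of standard deviation $s\geq0$ and then rounded to a grid of mesh $q\geq s$, with subtractive dithering. In other words,
\[
Y_{ij}=q\,\mathrm{round}\{(M_{ij}+e_{ij}+\xi_{ij})/q\}-\xi_{ij},
\]
where the known dithers $\xi_{ij}$ are i.i.d.\ uniform on $(-q/2,q/2)$. The error $Y_{ij}-M_{ij}-e_{ij}$ is uniform on the same interval and independent of $e_{ij}$ \citep{GS93}. Thus~\eqref{eq:model} holds with log-concave noise. Moreover $Y_{ij}$ determines $\xi_{ij}$, so the dithers carry no further information.

\begin{corollary}
\label{coro:quant}
In this model, the minimax entrywise error is of order $\min\{\rho_0,\ qt+\sqrt{qst}\}$, uniformly in $0\leq s\leq q$. The estimator $\widehat M$ attains it without knowing $s$.
\end{corollary}

Treating the rounding error as generic bounded noise gives only $q\sqrt t$. For $s=0$, an error inversely proportional to the sample size was known, up to logarithms, for quantized dense random measurements \citep{CY24}. Corollary~\ref{coro:quant} establishes it when individual entries are sampled.

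\appendix

\section{Proofs}
\label{sec:proofs}

\subsection{Auxiliary results}

Give the unobserved entries independent labels uniform on $(\pi,1)$, so that all $N$ labels are i.i.d.\ uniform on $(0,1)$. The \emph{past} at the time a batch is drawn consists of the positions, labels, observations and variables $Z_{ij}$ of the entries already read. The rate of the batch is a function of the past. Given the past, the unread entries have independent labels uniform on $(T,1)$, and their errors are still i.i.d.\ with law $F$. The budget ensures that $T\leq\eta^2\pi$, so only observed entries are read.

If $\theta_0>\eta^2\pi$, no batch is drawn and Theorem~\ref{theo:valid} is trivial. We assume the contrary, so that $\eta^2n\geq\eta^{-6}\ell$. Call a past \emph{sparse} if at most $2\eta^2n_2$ entries have been read in each row and at most $2\eta^2n_1$ in each column. Apply Chernoff's bound to the set of entries with label at most $\eta^2$. It shows that all pasts are sparse outside an event of probability at most $(n_1+n_2)e^{-\eta^2n/3}\leq N^{-3}$.

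We use the following consequence of the matrix Bernstein inequality \citep[Theorem~1.6]{T12}. Let $X_1,X_2,\ldots$ be finitely many independent centered $d_1\times d_2$ matrices with $d_1+d_2\leq N$. Suppose that $\|X_l\|\leq\beta$ and that $\sum\E X_lX_l^\top$ and $\sum\E X_l^\top X_l$ have norm at most $v$. Then
\begin{equation}
\label{eq:bernstein}
\Big\|\sum X_l\Big\|\leq C(\sqrt{v\ell}+\beta\ell)\quad\text{with probability at least }1-N^{-6}.
\end{equation}

In Lemmas~\ref{lem:smooth}--\ref{lem:nystrom} and in the proof of Theorem~\ref{theo:valid}, the constants $c$ and $C$ are absolute and do not depend on $c_0$. We assume $\mathcal{B}(\kappa)$ and consider one step for which
\[
\Delta=M-\widetilde M\quad\text{satisfies}\quad\|\Delta\|_\infty\leq\rho .
\]
Let $G$, $\overline G=1-G$ and $g$ be the distribution function, survival function and density of $\varepsilon+bZ$. Note that $R_{ij}=\varepsilon_{ij}+bZ_{ij}+\Delta_{ij}$.

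\begin{lemma}
\label{lem:smooth}
For all $x$ and $y$, we have $g(x+y)\leq e^{|y|/b}g(x)$, $g(x)\leq\kappa/\sigma$ and $|G(x)-F(x)|\leq b\,g(x)$.
\end{lemma}

\begin{proof}
The first claim follows from $g(x)=\E e^{-|x-\varepsilon|/b}/(2b)$, and the second from $g\leq\sup f$. For $z\neq0$ we have $|\Prob(bZ\leq z)-\ind\{z>0\}|=e^{-|z|/b}/2$. Taking $z=x-\varepsilon$ and integrating gives the third.
\end{proof}

In particular, a shift by $|y|\leq\rho$ changes any probability under $G$ by a factor between $e^{-\eta}$ and $e^{\eta}$.

\begin{lemma}
\label{lem:levels}
Given a sparse past before part (a), with probability at least $1-N^{-3}$ the $\widehat q_j$ exist and, for all $j$ with $p_j\geq1/n$,
\begin{equation}
\label{eq:levels}
|\overline G(\widehat q_j)/p_j-1|\leq10\eta\ \ (j\geq0),\qquad |G(\widehat q_j)/p_j-1|\leq10\eta\ \ (j\leq0).
\end{equation}
\end{lemma}

\begin{proof}
Fix $j\geq0$ and put $\mu=\theta_0Np_j\geq\eta^{-6}\ell$. Define $x_\pm$ by $\overline G(x_\pm)=(1\pm10\eta)p_j$. The number of residuals in the batch that exceed $x$ is a sum of independent Bernoulli variables. Its mean lies between $(1-2\eta^2)e^{-\eta}\theta_0N\overline G(x)$ and $e^{\eta}\theta_0N\overline G(x)$. This mean is at least $(1+5\eta)\mu$ for $x=x_+$ and at most $(1-5\eta)\mu$ for $x=x_-$. By Chernoff's bound, outside an event of probability $2e^{-c\eta^2\mu}$, the first count is at least $\mu$ and the second is less than $\mu$. Then $x_+<\widehat q_j\leq x_-$. The case $j<0$ is symmetric, and the two statements for $j=0$ are equivalent. A union bound concludes, for $c_0$ small enough.
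\end{proof}

Under~\eqref{eq:levels}, the $\widehat q_j$ are strictly increasing and
\begin{equation}
\label{eq:mass}
|\Prob(\varepsilon+bZ\in J_j)/p_j-1|\leq30\eta\leq 0.3 .
\end{equation}
The next lemma is the inversion step.

\begin{lemma}
\label{lem:score}
Suppose that~\eqref{eq:levels} holds and that $K$ exists. Regard $\phi$ as fixed and put $m(y)=\E\phi(\varepsilon+bZ+y)$. Then, for $|y|\leq\rho$,
\[
|m(y)-m(0)-y|\leq C\eta\rho,\qquad \E\phi^2(\varepsilon+bZ+y)\leq\frac{18b^2}{p},\qquad \sup|\phi|\leq\frac{8b}{p}.
\]
Moreover $\sigma\leq3\kappa b/p$.
\end{lemma}

\begin{proof}
The function $\psi$ vanishes at $\widehat q_0$, has slope $w_j^{-2}$ on $J_j$ for $1\leq|j|\leq K$, and has slope $0$ elsewhere. Hence
\[
m'(y)=\widehat\I_K^{-1}\sum_{1\leq|j|\leq K}w_j^{-2}\,\Prob(\varepsilon+bZ+y\in J_j).
\]
By~\eqref{eq:mass} and Lemma~\ref{lem:smooth}, $|m'(y)-1|\leq C\eta$ for $|y|\leq\rho$. This proves the first bound.

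For $x\geq\widehat q_0$ we have $0\leq\psi(x)\leq\sum_{j=1}^Kw_j^{-1}\ind\{x>\widehat q_{j-1}\}$, and $\Prob(\varepsilon+bZ+y>\widehat q_{j-1})\leq3p_j$. The expectation of $\psi^2$ over this side is thus at most
\[
3\sum_{j,k=1}^K\frac{p_{\max(j,k)}}{w_jw_k}=3\sum_{j,k=1}^K\frac{\sqrt{p_j}}{w_j}\frac{\sqrt{p_k}}{w_k}\,2^{-|j-k|/2}\leq18\sum_{j=1}^K\frac{p_j}{w_j^2},
\]
because $\sum_{l\in\mathbb Z}2^{-|l|/2}<6$. Adding the other side gives $\E\psi^2\leq18\widehat\I_K$. Since $\widehat\I_K\geq p/b^2$, the second bound follows.

By Lemma~\ref{lem:smooth}, $\log G$ and $\log\overline G$ are $b^{-1}$-Lipschitz. Thus~\eqref{eq:levels} gives $w_j\geq b\log(1.8/1.1)\geq b/3$. Note that $\sum_{1\leq|j|\leq k}p_j^{-1}\leq4/p_k$. If $K\geq2$, the Cauchy--Schwarz inequality and the minimality of $K$ yield
\[
\sum_{1\leq|j|\leq K-1}w_j^{-1}\leq(4\widehat\I_{K-1}/p_{K-1})^{1/2}\leq2/b .
\]
In all cases $\sup|\psi|\leq2/b+6/b$, which gives the third bound.

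Finally, $g\leq\kappa/\sigma$ and~\eqref{eq:mass} give $w_j\geq0.7p_j\sigma/\kappa$. Therefore $p/b^2\leq\widehat\I_K\leq9\kappa^2/(\sigma^2p)$.
\end{proof}

\begin{lemma}
\label{lem:center}
Given a sparse past before part (b) for which~\eqref{eq:levels} holds, with probability at least $1-N^{-3}$ we have $|\overline\phi-\overline R-m(0)|\leq C\eta\rho$.
\end{lemma}

\begin{proof}
Let $\overline\Delta$ be the average of $\Delta_{ij}$ over the $N'\geq N/2$ unread entries. By Lemma~\ref{lem:score}, $|\E\overline\phi-m(0)-\overline\Delta|\leq C\eta\rho$. The independent terms making up $\overline\phi$ are bounded by $Cb/(p\theta N)$ and have total variance at most $Cb^2/(p\theta N)$. As $\ell/(p\theta N)=\eta^6n/N\leq\eta^6$, inequality~\eqref{eq:bernstein} gives $|\overline\phi-\E\overline\phi|\leq Cb\eta^3\leq C\eta\rho$.

Now put $\omega=\ell/(\theta N)$, so that $H=\eta\rho/\omega$. Since $N\geq n^2$ and $p\geq1/n$, we have $\omega=\eta^6pn/N\leq\eta^6p^2$. Lemma~\ref{lem:score} and $\kappa\leq1/\eta$ give $\sigma^2+\rho^2\leq10\rho^2/(\eta^4p^2)$. Hence
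\[
(\sigma^2+\rho^2)\,\omega\leq10\eta^2\rho^2 .
\]
The variable $Y_{ij}-\widetilde M_{ij}$ has mean $\Delta_{ij}$ and second moment at most $\sigma^2+\rho^2$. Truncation changes its mean by at most $(\sigma^2+\rho^2)/H\leq10\eta\rho$, so $|\E\overline R-\overline\Delta|\leq10\eta\rho$. By~\eqref{eq:bernstein},
\[
|\overline R-\E\overline R|\leq C\{\sqrt{(\sigma^2+\rho^2)\omega}+H\omega\}\leq C\eta\rho .
\]
The term $\overline\Delta$ cancels in $\overline\phi-\overline R$.
\end{proof}

The next lemma is deterministic. It is the only place where incoherence is used beyond the bound on the rank.

\begin{lemma}
\label{lem:nystrom}
Let $M\in\mathcal{M}(\nu,\rho_0)$ and $A=M+E$, with $\|E\|\leq\lambda/2$. Let $UDV^\top$ be the part of the singular value decomposition of $A$ with singular values above $\lambda$. Then $D$ has size at most $\nu$. If the rows of $E_1=L_1-MV$ have norm at most $\delta\sqrt{n_2}$, and those of $E_2=L_2-M^\top U$ have norm at most $\delta\sqrt{n_1}$, then
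\[
\|L_1D^{-1}L_2^\top-M\|_\infty\leq\frac{11\nu\lambda}{4\sqrt N}+3\sqrt\nu\,\delta+\frac{\delta^2\sqrt N}{\lambda}.
\]
\end{lemma}

\begin{proof}
By Weyl's inequality, at most $\mathrm{rank}(M)\leq\nu$ singular values of $A$ exceed $\lambda$. With $A^+=VD^{-1}U^\top$,
\[
L_1D^{-1}L_2^\top-M=(MA^+M-M)+E_1D^{-1}U^\top M+MVD^{-1}E_2^\top+E_1D^{-1}E_2^\top .
\]
The matrices $AA^+$ and $A^+A$ are orthogonal projections, $\|A^+\|\leq1/\lambda$, and $\|AA^+A-A\|\leq\lambda$. Substituting $M=A-E$ gives
\[
\|MA^+M-M\|\leq\lambda+3\|E\|+\|E\|^2/\lambda\leq11\lambda/4 .
\]
The matrix $X=MA^+M-M$ satisfies $X=P_1XP_2$. Each of its entries is therefore at most $\nu\|X\|/\sqrt N$ in absolute value.

Next, $D^{-1}U^\top M=V^\top-D^{-1}U^\top E$ has norm at most $3/2$. As $M=MP_2$, its columns have norm at most $(3/2)\sqrt{\nu/n_2}$. The entries of the second term are thus bounded by $(3/2)\sqrt\nu\delta$, and the third term is symmetric. The entries of the fourth are bounded by $\delta^2\sqrt N/\lambda$.
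\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Proposition~\ref{prop:rate}]
Since $h'=(f'/f)\circ Q$, Condition $\mathcal{C}(\kappa)$ gives $|(\log a)'(u)|\leq(\kappa+1)/u_*$ almost everywhere. Also $\int_{u_j}^{u_{j+1}}\dd u/u_*=\log2$ for every $j$. Consequently
\begin{equation}
\label{eq:compare}
4^{-\kappa-1}\leq a(u)/a_j\leq4^{\kappa+1}\qquad\text{for }u\in[u_{j-2},u_{j+2}].
\end{equation}
Splitting $\I(p_k)=\int_{u_{-k}}^{u_k}a(u)^{-2}\dd u$ at the points $u_j$ proves (i).

By (i) and~\eqref{eq:compare}, $\I(p_{k+1})\leq C\I(p_k)$. As $\I$ is decreasing, $r$ is increasing and $r(t)\leq Cr(t/2)$. The bound $h\leq\kappa/\sigma$ gives $\I(t)\leq2\kappa^2/(\sigma^2t)$, which is the lower bound on $r$. By Chebyshev's inequality, $\int_{1/4}^{3/4}h^{-1}=Q(3/4)-Q(1/4)\leq4\sigma$. H\"older's inequality then gives
\[
\I(t)\geq4\int_{1/4}^{3/4}h^2\geq\frac{4\cdot2^{-3}}{(4\sigma)^2}=\frac1{32\sigma^2},
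\]
and (ii) follows.

For (iii), let $\chi(u)=\min\{1,(u_*/t-1)_+\}$ and $v=\sqrt f\,\chi(F)$. The function $v$ is absolutely continuous, with compact support in $\{0<F<1\}$, and $\|\sqrt f-v\|_{L^2}^2\leq4t$. Its derivative is $f'\chi(F)/(2\sqrt f)+f^{3/2}\chi'(F)$. After the change of variable $u=F(x)$, the squared $L^2$ norms of these two terms are seen to be at most $\kappa^2\I(t)/4$ and $t^{-2}\int_{t\leq u_*\leq2t}h^2\leq4\I(t)$. Therefore
\[
\|\sqrt{f(\cdot-\delta)}-\sqrt f\|_{L^2}\leq4\sqrt t+|\delta|\,\|v'\|_{L^2}\leq4\sqrt t+|\delta|(2+\kappa/2)\sqrt{\I(t)}\leq(6+\kappa/2)\sqrt t .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:valid}]
Consider a step with $\|\Delta\|_\infty\leq\rho$ in which the conclusions of Lemmas~\ref{lem:levels} and~\ref{lem:center} hold. Condition on a sparse past before part (c). Lemmas~\ref{lem:score} and~\ref{lem:center}, together with $m(0)^2\leq18b^2/p$, show that for each unread entry
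\[
|\E\zeta_{ij}-\Delta_{ij}|\leq C\eta\rho,\qquad\E\zeta_{ij}^2\leq Cb^2/p,\qquad|\zeta_{ij}|\leq Cb/p .
\]
Write $S=\Delta+B+W$, with $W=S-\E S$. We have $|B_{ij}|\leq C\eta\rho$ on unread entries and $B_{ij}=-\Delta_{ij}$ on the others. Since the past is sparse,
\begin{equation}
\label{eq:bias}
\max_i|B_{i\cdot}|\leq C\eta\rho\sqrt{n_2},\qquad\max_j|B_{\cdot j}|\leq C\eta\rho\sqrt{n_1}.
\end{equation}
The entries of $W$ are independent and centered. Since $p\theta=\ell/(\eta^6n)$ and $b=\rho/\eta$, they satisfy
\begin{equation}
\label{eq:noise}
\E W_{ij}^2\leq C\eta^4\rho^2n/\ell,\qquad|W_{ij}|\leq C\eta^5\rho n/\ell .
\end{equation}
By~\eqref{eq:bias}, $\|B\|\leq\|B\|_{\mathrm F}\leq C\eta\rho\sqrt N$. By~\eqref{eq:bernstein} and $n\max(n_1,n_2)=N$, we have $\|W\|\leq C\eta^2\rho\sqrt N$ with probability at least $1-N^{-6}$. For $c_0$ small enough, it follows that
\[
\|\widetilde M+S-M\|\leq C\eta\rho\sqrt N\leq\lambda/2 .
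\]
By Lemma~\ref{lem:nystrom}, $U$ and $V$ then have at most $\nu$ columns.

Now condition on a sparse past before part (d), so that $U$ and $V$ are fixed. As above, $S'=\Delta+B'+W'$, where $B'$ and $W'$ satisfy~\eqref{eq:bias} and~\eqref{eq:noise}. We have
\[
L_1-MV=-\Delta(V-V_\circ)+B'V_\circ+W'V_\circ .
\]
Let $v_j$ be the rows of $V$, so that $\sum_j|v_j|^2\leq\nu$. The discarded rows have norm larger than $\nu/(\eta\sqrt{n_2})$, so the sum of their norms is at most $\eta\sqrt{n_2}$. Each row of the first term therefore has norm at most $\eta\rho\sqrt{n_2}$. Since $\|V_\circ\|\leq1$, each row of the second term has norm at most $C\eta\rho\sqrt{n_2}$. A row of the third term is a sum of independent centered vectors. Their total second moment is at most $C\nu\eta^4\rho^2n/\ell$, and each has norm at most $C\nu\eta^4\rho n/(\ell\sqrt{n_2})$. By~\eqref{eq:bernstein} and $\nu\eta\leq1$, this row has norm at most $C\eta\rho\sqrt{n_2}$ with probability at least $1-N^{-6}$. The same argument applies to $L_2$.

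By a union bound, with probability at least $1-N^{-3}$, Lemma~\ref{lem:nystrom} applies with $\delta=C\eta\rho$. For $c_0$ small enough it gives
\[
\|L_1D^{-1}L_2^\top-M\|_\infty\leq\left(\frac{11}{64}+3C\eta\sqrt\nu+16C^2\eta^2\nu\right)\rho\leq\frac\rho2 .
\]

The inequality $\|\Delta\|_\infty\leq\rho$ holds at the first step, and we have shown that it passes from one step to the next. At most $1/\theta_0\leq n$ steps draw a batch. Each of their batches fails with conditional probability at most $N^{-3}$, given a sparse past without an earlier failure. The probability of a non-sparse past or of a failure is thus at most $(4n+1)N^{-3}\leq1/N$. Let $\mathcal{G}$ be the complementary event. On $\mathcal G$ we have $\|\widehat M-M\|_\infty\leq\widehat\rho$, and~\eqref{eq:levels} holds each time the batch of part (a) is drawn.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:upper}]
Constants now depend on $\kappa$. We have $\theta_0/(\eta^2\pi)=(\kappa/c_0)^8t$, so $\theta_0\leq\eta^2\pi$ when the constant $c$ of the theorem is small. We work on $\mathcal{G}$. Since $\widehat\rho\leq\rho_0$ always, it remains to prove that $\widehat\rho\leq Cr(t)$.

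\emph{The empirical spacings.} We claim that~\eqref{eq:levels} implies
\begin{equation}
\label{eq:spacing}
w_j\leq C_1(a_j+b).
\end{equation}
By symmetry take $j\geq1$, and assume $w_j\geq10b$, since otherwise there is nothing to prove. On $J_j$ we have $0.9p_j\leq\overline G\leq2.2p_j$, and $\int_{J_j}g\leq1.3p_j$. Each of the two outer thirds of $J_j$ therefore contains a point $x$ with $g(x)\leq3.9p_j/w_j$. At such a point, Lemma~\ref{lem:smooth} gives $|F(x)-G(x)|\leq0.39p_j$. Hence $1-F(x)\in[p_j/2,3p_j]$, and so $F(x)\in[u_{j-2},u_{j+1}]$. The two points are at least $w_j/3$ apart. By~\eqref{eq:compare},
\[
\frac{w_j}3\leq Q(u_{j+1})-Q(u_{j-2})=\int_{u_{j-2}}^{u_{j+1}}\frac{a(u)}{u_*}\dd u\leq Ca_j ,
\]
which proves~\eqref{eq:spacing}.

\emph{The selected level.} Fix an integer $k_0\geq1$ with $2^{k_0}\geq4C_1^2$. Suppose that $k>k_0$, $p_k\geq1/n$ and $b^2\widehat\I_k<p_k$. For $1\leq|j|\leq k-k_0$ we then have $w_j^2>b^2p_j/p_k\geq4C_1^2b^2$. By~\eqref{eq:spacing}, this forces $a_j>b$ and $w_j\leq2C_1a_j$. Proposition~\ref{prop:rate}(i) now gives $\I(p_{k-k_0})\leq C\widehat\I_k\leq Cp_k/b^2$. It follows that
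\[
r(p_{k-k_0})\geq c_1b
\]
for a constant $c_1>0$.

Number the steps $s=0,1,\ldots$, so that step $s$ has $b=b_s=2^{-s}\rho_0/\eta$. Let $k_s$ be the number of integers $k\geq1$ with $r(p_k)\geq c_1b_s$. It is finite and nondecreasing in $s$, and $r(p_{k_s+1})<c_1b_s$. Apply the preceding paragraph with $k=k_s+k_0+1$. If $p_k\geq1/n$ and the batch of part (a) is drawn at step $s$, then $K$ exists and $K\leq k_s+k_0+1$. The four batches of that step then require a total rate of at most $C\theta_02^{k_s}$.

\emph{The budget.} For $k\geq1$, the equality $k_s=k$ means $r(p_{k+1})<c_1b_s\leq r(p_k)$. By Proposition~\ref{prop:rate}(ii), this holds for at most $C$ values of $s$. The equality $k_s=0$ implies $c_1b_s>r(1/4)\geq\sigma/(6\kappa)$, which holds for at most $C\log(2+\nu\rho_0/\sigma)$ values of $s$. Therefore, for every $s$,
\[
\frac{1}{\eta^2\pi}\sum_{s'=0}^{s}C\theta_02^{k_{s'}}\leq C't\left\{2^{k_s}+\log(2+\nu\rho_0/\sigma)\right\}.
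\]
Choose $c_2>0$ so small that $2^{k_s}\leq c_2/t$ implies both $C't2^{k_s}\leq1/2$ and $p_{k_s+k_0+1}\geq t$. Note that $t\geq1/n$. Take the constant $c$ of the theorem so small that $C't\log(2+\nu\rho_0/\sigma)\leq1/2$ and $t\leq\min(c_2/2,1/4)$. By induction, every step $s$ with $2^{k_s}\leq c_2/t$ is completed.

If the procedure halts at step $s$, we thus have $2^{k_s}>c_2/t$. Then $k_s\geq1$ and $p_{k_s}<t/(2c_2)\leq1/4$. By Proposition~\ref{prop:rate}(ii),
\[
\widehat\rho=\eta b_s\leq r(p_{k_s})/c_1\leq Cr(t).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:lower}]
By transposition, assume $n_1\geq n_2=n$. Let $x\in\{1,\ell\}$ and put
\[
t_0=\frac{x}{8(6+\kappa/2)^2\pi n},\qquad\delta=\min\{\rho_0/2,\ r(t_0)\}.
\]
By Proposition~\ref{prop:rate}(ii), $\delta\geq c\min\{\rho_0,r(x/(\pi n))\}$. Consider the matrices
\[
M_{ij}=\rho_0/2+\delta\omega_i,\qquad\omega\in\{0,1\}^{n_1}.
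\]
They have rank one and entries in $[\rho_0/2,\rho_0]$, so they belong to $\mathcal{M}(4,\rho_0)$. Let $\omega$ be uniformly distributed. The pairs formed by $\omega_i$ and the data in row $i$ are then independent.

Let $\mathsf h^2$ be the integral in Proposition~\ref{prop:rate}(iii), so that $\mathsf h^2\leq x/(8\pi n)\leq1$. The Hellinger affinity between the two possible laws of a row is $\alpha=(1-\pi\mathsf h^2/2)^n$, and $\alpha^2\geq e^{-2\pi n\mathsf h^2}\geq e^{-x/4}$. By Le Cam's inequality, the Bayes error for guessing $\omega_i$ is at least $\alpha^2/4\geq e^{-x/4}/4$.

Given $\check M$, guess $\omega_i$ by choosing the constant row nearest to row $i$ of $\check M$. A wrong guess implies $|\check M_{i\cdot}-M_{i\cdot}|^2\geq n\delta^2/4$, and hence $\|\check M-M\|_\infty\geq\delta/2$. With $x=1$, the Bayes risk in $\|\cdot\|^2_{\mathrm F}/N$ is at least $e^{-1/4}\delta^2/16$, which is the second claim.

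Take now $x=\ell$. The posterior distribution of $\omega$ is a product, so the probability that all guesses are right is at most
\[
(1-N^{-1/4}/4)^{n_1}\leq\exp(-N^{1/4}/4),
\]
because $n_1\geq\sqrt N$. This proves the first claim.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{coro:quant}]
By scaling, take $q=1$. In view of Corollary~\ref{coro:minimax}, it suffices to show that $\I(t)\asymp1/(t+s)$. This is immediate for $s=0$. For $0<s\leq1$, translate the noise so that its uniform component lives on $(0,1)$. With $\Phi$ the standard normal distribution function,
\[
f(x)=\Phi(x/s)-\Phi((x-1)/s)\asymp\Phi(x/s)\qquad\text{for }x\leq1/2,
\]
because, by log-concavity of $\Phi$, the ratio of the two terms is at most $\Phi(-1/2)/\Phi(1/2)<1$. Thus $f\asymp1$ on $[0,1/2]$, $F(0)\asymp s$, and $f(x)/F(x)\asymp(1+|x|/s)/s$ for $x<0$. Also $F(0)\leq\int_0^1\Phi(-u)\dd u<1/3$. The levels $u\in[\max(t,F(0)),1/2]$ therefore contribute an amount of order $1/(t+s)$ to $\I(t)$. The lower levels contribute only if $t<F(0)$, and then at most $\int_{-\infty}^0f^3/F^2\leq C/s$. The upper half of the distribution is symmetric.
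\end{proof}

\end{document}
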